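\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,indentfirst}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}[lem]{Definition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newcommand{\e}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\G}{\mathsf G}
\newcommand{\bc}{\mathbf c}
\newcommand{\TV}{\operatorname{TV}}

\begin{document}
\title{Universal corrections to the probability of presence in homogeneous fragmentations and branching random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a conservative homogeneous fragmentation, the fragments of size about $\e^{-vt}$ at time $t$ pass from being exponentially numerous to being exponentially unlikely as $v$ crosses a critical rate. We study their probability of presence at this transition. Under Cram\'er's condition, we prove that it has an asymptotic expansion {\bf to all orders} in $t^{-1/2}$ and $\log t$. Up to an error $O(1/t)$ it is a translate of the critical travelling wave. After Bramson's logarithm, the translation contains two explicit {\bf universal} terms, of orders $t^{-1/2}$ and $t^{-1}\log t$. The same holds for the minimum and the extremal process of general branching random walks and branching L\'evy processes. For these models this proves the predictions of Ebert and van Saarloos and of Berestycki, Brunet and Derrida, which had been established for branching Brownian motion, and it gives the exact rate in A\"{\i}d\'ekon's limit theorem. The expansion to all orders is new even for the Fisher--KPP equation.
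\end{abstract}

\noindent{\bf A.M.S. Classification.} 60J80, 60G70, 60G51, 35C07.

\section{Introduction and main results}

A homogeneous fragmentation describes a unit mass which falls apart in continuous time, each piece evolving independently like a rescaled copy of the whole. A full account is in Bertoin's book \cite{Bbook}. Let $X_1(t)\ge X_2(t)\ge\cdots$ be the masses at time $t$. We suppose that no mass is lost. The law of the process is then given by a non-zero dislocation measure $\nu$, carried by the ranked sequences $s\ne(1,0,\dots)$ with sum $1$, such that $\int(1-s_1)\,\nu(\dd s)<\infty$. For $q\ge0$ one has $\E\sum_iX_i(t)^{q+1}=\e^{-t\kappa(q)}$, where
\[
\kappa(q)=\int_{(0,\infty)}(1-\e^{-qx})\,L(\dd x),\qquad L(\dd x)=\e^{-x}\sum_j\nu(-\log s_j\in\dd x).
\]
Let $\bar p>0$ be the solution of $\kappa(p)=(p+1)\kappa'(p)$, and set $v_{\min}=\kappa'(\bar p)$ and $\gamma=\bar p+1$.

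Krell and Rouault \cite{KR} ask how likely it is that abnormally large fragments are present. For $0<a<b\le\infty$, consider as they do the set
\[
\widetilde G_{v,a,b}(t)=\{i:\ a\e^{-vt}<X_i(t)<b\e^{-vt}\}.
\]
For $v=\kappa'(p)$ put $C(v)=(p+1)v-\kappa(p)$. Under mild conditions, two regimes are known.

$\bullet$ If $v>v_{\min}$, the cardinality of $\widetilde G_{v,a,b}(t)$ grows exponentially at rate $C(v)>0$ (\cite{Beres}, \cite{BR2}).

$\bullet$ If $v<v_{\min}$, then $C(v)<0$ is the exponential rate of the probability of presence \cite{KR}. More precisely \cite{BR3}, there is $K(v)>0$ such that
\begin{equation}\label{sharp}
\PP(\widetilde G_{v,a,b}(t)\ne\emptyset)\sim K(v)\,t^{-1/2}\e^{tC(v)}.
\end{equation}

This paper is about the transition between them, which is where the largest fragments are found. To describe it, we place a particle at
\begin{equation}\label{defV}
V_i(t)=-\gamma\,(\log X_i(t)+v_{\min}t)
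\end{equation}
for each fragment, and we define
\begin{equation}\label{defpsi}
\psi(r)=\log\E\sum_i\e^{-(1+r)V_i(1)},\qquad \sigma^2=\psi''(0).
\end{equation}
Thus $\psi(0)=\psi'(0)=0$, $\sigma^2=-\gamma^2\kappa''(\bar p)$ and $\psi'''(0)=-\gamma^3\kappa'''(\bar p)$. The limit of the derivative martingale and the critical travelling wave are
\begin{equation}\label{defw}
Z=\lim_{n\to\infty}\sum_iV_i(n)\e^{-V_i(n)},\qquad w(y)=1-\E\exp(-Z\e^{-y}).
\end{equation}
Kyprianou, Lane and M\"orters \cite{KLM} showed that the minimum $M_t=\min_iV_i(t)$ is close to $\frac32\log t$. For general branching random walks, A\"{\i}d\'ekon \cite{Aid} proved that $\PP(M_n\le\frac32\log n-y)$ converges to a translate of $w(y)$, and Madaule \cite{Mad} obtained the limit of the extremal process. Dadoun \cite{Dad} derived the limit law of the largest fragment. These results extend Bramson's theorem \cite{Bram} on the Fisher--KPP equation. They give no rate of convergence.

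Much more is predicted. By formal matched asymptotics, Ebert and van Saarloos \cite{EvS} found that the logarithm should be followed by a universal term of order $t^{-1/2}$ for every pulled front, including those of non-local and discrete-time equations. Berestycki, Brunet and Derrida (\cite{BBD1}, \cite{BBD2}) predicted a further universal term, of order $t^{-1}\log t$. The first correction was proved for a linear model in \cite{Hen} and \cite{BBHR}. For the Fisher--KPP equation, that is for branching Brownian motion, the two corrections were proved by Nolen, Roquejoffre and Ryzhik \cite{NRR} and by Graham \cite{Gra} respectively. Graham also predicted the form of an expansion to arbitrary order. As far as we know, neither correction has been proved for fragmentations or for general branching random walks, and the full expansion has not been proved even for branching Brownian motion.

We prove all three predictions. For fragmentations, we only need the usual condition for Edgeworth expansions.

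\medskip
\noindent{\bf Assumption A.} $\displaystyle\liminf_{k\to\infty}\int(1-\cos kx)\,L(\dd x)>0$.
\medskip

By the Riemann--Lebesgue lemma, this holds whenever $L$ is not singular, and in particular under the absolute continuity assumption of \cite{KR}. Set
\begin{equation}\label{defm}
\vartheta=\frac{15}2-9\log2+\frac{\psi'''(0)}{2\sigma^2},\qquad
m_t=\frac32\log t+\frac{3\sqrt{2\pi}}{\sigma\sqrt t}-\frac{3\vartheta}{2\sigma^2}\,\frac{\log t}t .
\end{equation}

\begin{theo}\label{thfrag}
Suppose that Assumption A holds, and let $0<a<b\le\infty$. There is $c\in\R$ such that, for $v=v_{\min}+(m_t-y)/(\gamma t)$,
\[
\PP(\widetilde G_{v,a,b}(t)\ne\emptyset)=w(y+c)+O(1/t)
\]
as $t\to\infty$, uniformly for $y$ bounded from below. This probability also has an expansion to all orders, of the form (\ref{full}) below.
\end{theo}

The choice $b=\infty$ gives the law of the largest fragment.

Theorem \ref{thfrag} is a case of a general result. Let $(V_i(t))_i$, $t\in\TT$, be a branching random walk ($\TT=\mathbb Z_+$) or a branching L\'evy process in the sense of \cite{BM} ($\TT=\R_+$), started from one particle at $0$. Write $V_i=V_i(1)$. The number of these points may be zero or infinite, and they may depend on each other arbitrarily. We keep the notation (\ref{defpsi}), (\ref{defw}) and (\ref{defm}).

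\medskip
\noindent{\bf Assumption B.} We have $\E\sum_i\e^{-V_i}=1$ and $\E\sum_iV_i\e^{-V_i}=0$. For some $\delta\in(0,1/2]$,
\[
\E\Big[\Big(\sum_i\e^{-\theta V_i}\Big)^{1+\delta}\Big]<\infty\quad\hbox{for }|\theta-1|\le\delta,
\qquad\hbox{and}\qquad
\limsup_{k\to\infty}\Big|\E\sum_i\e^{-(1+\ii k)V_i}\Big|<1 .
\]

The two equalities are the standard normalization of the boundary case, and the last inequality is Cram\'er's condition. For $u_0:\R\to[0,1]$, let
\begin{equation}\label{defu}
u_t(x)=1-\E\prod_i\big(1-u_0(x+V_i(t))\big).
\end{equation}
Our main result is the following.

\begin{theo}\label{thmain}
Suppose that Assumption B holds. Suppose that $u_0$ has bounded variation, vanishes near $+\infty$, and is not almost everywhere zero. There is $c\in\R$ such that the following estimates hold as $t\to\infty$ in $\TT$, uniformly for $y$ bounded from below.
\begin{enumerate}
\item There are functions $\Phi_j$, polynomial in their first variable and smooth in the second, such that for every $N$
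\begin{equation}\label{full}
u_t\big(y-\tfrac32\log t\big)=w(y+c)+\sum_{j=1}^Nt^{-j/2}\,\Phi_j(\log t,y+c)+o(t^{-N/2}).
\end{equation}
The functions $\Phi_1,\dots,\Phi_N$ depend on $u_0$ only through $\lfloor N/2\rfloor$ real parameters.
\item With $m_t$ given by (\ref{defm}),
\begin{equation}\label{univ}
u_t(y-m_t)=w(y+c)+O(1/t).
\end{equation}
\end{enumerate}
\end{theo}

For $u_0=\mathbf 1_{(-\infty,0]}$ we get $\PP(M_t\le m_t-y)=w(y+c)+O(1/t)$. Since $w'<0$, the error in A\"{\i}d\'ekon's theorem is exactly of order $t^{-1/2}$. Also, in the absence of extinction, each quantile of $M_t$ equals $m_t+\hbox{const}+O(1/t)$. Other choices of $u_0$ give the Laplace functionals of the extremal process. The Fisher--KPP equation corresponds to $\psi(r)=r^2$, and the position $2t-m_t$ of its front is then
\[
2t-\frac32\log t-\frac{3\sqrt\pi}{\sqrt t}+\frac98(5-6\log2)\frac{\log t}t,
\]
in agreement with \cite{NRR} and \cite{Gra}. We do not treat the lattice case, in which $M_t-\frac32\log t$ has no limit law.

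The same analysis shows how the estimate (\ref{sharp}) degenerates at the critical rate.

\begin{prop}\label{propK}
Suppose that Assumption A holds, and let $v=\kappa'(\bar p+\gamma r)$. As $r\downarrow0$, the constant $K(v)$ in (\ref{sharp}) has an expansion to all orders in $r$ and $\log r$. For some constants $k_0,k_1$,
\[
\log K(v)=\log r+k_0+3r\log r+k_1r+\vartheta r^2\log r+O(r^2).
\]
\end{prop}

For the Fisher--KPP equation, the corresponding terms were found by Brunet \cite{Bru}. For leading-order asymptotics of branching random walks between the two regimes, see Chataignier and Luo \cite{CL}.

Let us describe the method. As in \cite{EvS}, we match an expansion near the front with an expansion ahead of it. As in \cite{NRR} and \cite{Gra}, we then compare the true solution with an approximate one by means of the heat equation on a half-line. The use of Laplace transforms with logarithmic singularities is suggested by \cite{BBD2} and \cite{Bru}.

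In our setting there is no differential equation, and two new arguments replace it. First, we invert the linearization at $w$ by a probabilistic construction of supersolutions. Second, we prove a stability theorem which uses no information on the non-linear term beyond a contraction inequality and its smallness ahead of the front. It says that the difference between the solution and an approximate solution is, to leading order, a Dirichlet mode of the heat equation. Our approximate solutions have exactly one free parameter for each mode, so the modes can be removed one after the other.

Section 2 collects the facts that we use on branching processes and random walks. Section 3 introduces the two expansions and states their properties. The theorems are proved in Section 4, and Proposition \ref{propK} in Section 5.

\section{Background on branching processes and random walks}

From now on Assumption B is in force and $u_0$ is as in Theorem \ref{thmain}. Constants $C$ may change from line to line. A quantity is \emph{negligible} if it is $O(t^{-K})$ for every $K$, and $O^*$ denotes a bound up to a power of $\log t$. We put $\ell_t=\log^2t$, so that $\e^{-\eta\ell_t}$ is negligible for every $\eta>0$. For a function $u$, we write $\tilde u(x)=\e^xu(x)$, and $\TV(u)$ is its total variation.

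\subsection{The evolution equation}

For $s\in\TT$ define
\[
T_su(x)=1-\E\prod_i\big(1-u(x+V_i(s))\big),\qquad \cL_su(x)=\E\sum_iu(x+V_i(s)).
\]
The branching property gives $u_{t+s}=T_su_t$. Let $S$ be the random walk or L\'evy process such that $\mathbf Ef(S_s)=\E\sum_i\e^{-V_i(s)}f(V_i(s))$. It is centered, and $\mathbf E\e^{-rS_s}=\e^{s\psi(r)}$ for $|r|\le\delta$. The variable $S_1$ satisfies Cram\'er's condition, so $\sigma^2>0$. With $P_sf(x)=\mathbf Ef(x+S_s)$ we have
\[
\e^x\cL_su(x)=P_s\tilde u(x).
\]
The index $s$ is omitted when $s=1$.

We shall apply $T_s$ to functions such that $|u|\le2$ and $|u(x)|\le C\e^{-\theta x}$ for some $\theta\in[1-\delta,1]$. We use the formula above if $u\ge0$, and otherwise we \emph{define} $T_su=T_s(u_+)-\cL_s(u_-)$. All factors in the products then have modulus at most $1$. By telescoping,
\begin{align}
|T_su-T_sv|&\le\cL_s|u-v|,\label{contr}\\
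|T_su-\cL_su|(x)&\le2\,\E\Big[\Big(\sum_i|u(x+V_i(s))|\Big)^{1+\delta}\Big].\label{nonlin}
\end{align}
For (\ref{nonlin}), note that the difference is at most $\E\min(2\Sigma,\Sigma^2)$, where $\Sigma$ is the sum on the right.

\begin{lem}\label{apriori}
We have $\tilde u_t\le P_t\tilde u_0\le C$ and $\TV(\tilde u_t)\le C$. The function $\tilde u_t$ is negligible on $[\sqrt t\log t,\infty)$. For $s\in\TT\cap[0,1]$,
\begin{equation}\label{defect}
0\le P_s\tilde u_t(x)-\tilde u_{t+s}(x)\le C\e^{-\delta|x|}.
\end{equation}
\end{lem}

\begin{proof}
The first bound and the lower bound in (\ref{defect}) follow from (\ref{contr}) with $v=0$. Chernoff's inequality then gives the negligibility.

Let $v_0(x)$ be the variation of $u_0$ on $[x,\infty)$, and let $v_t=\cL_tv_0$. By (\ref{contr}), $u_t\le v_t$ and $|u_t(x)-u_t(x')|\le v_t(x)-v_t(x')$ for $x<x'$. Hence $\TV(\tilde u_t)\le2\int\tilde v_t=2\int\tilde v_0<\infty$.

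For $x\ge0$, the upper bound in (\ref{defect}) follows from (\ref{nonlin}), since the martingale $\sum_i\e^{-V_i(s)}$, $s\le1$, is bounded in $L^{1+\delta}$. For $x\le0$ it follows from $\tilde u_t(z)\le\min(C,\e^z)\le C\e^{\delta z}$.
\end{proof}

\subsection{Random walks and the travelling wave}

Let $\G_s$ be the convolution with the centered Gaussian law of variance $\sigma^2s$.

\begin{theo}\label{thrw}
\begin{enumerate}
\item For $x\ge0$ and $n\ge1$, $\ \mathbf P(\min_{k\le n}S_k\ge-x)\le C(1+x)n^{-1/2}$.
\item For every $K$, every $f$ of bounded variation and every $n\ge1$,
\[
\|P^nf-\G_nf\|_\infty\le C_K\big(n^{-1/2}\|f\|_\infty+n^{-K}\TV(f)\big).
\]
\end{enumerate}
\end{theo}

Point 1 is due to Kozlov \cite{Koz}. Point 2 is a form of the Edgeworth expansion (\cite{Fel}, XVI.4). Indeed, uniformly on half-lines, the law of $S_n$ is within $O(n^{-K})$ of a signed measure of mass $1$, whose total variation distance to the Gaussian law is $O(n^{-1/2})$.

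\begin{theo}\label{thaid}
The limit $Z\ge0$ exists and is not almost surely zero. We have $w=Tw$, and $w(y)\sim y\e^{-y}$ as $y\to\infty$. For some $c_*$, $\PP(M_n\le\frac32\log n-y)\to w(y+c_*)$ for every $y$.
\end{theo}

This is taken from A\"{\i}d\'ekon \cite{Aid}, Theorem 1.1 and Proposition 4.1; for the tail of $Z$ see also \cite{BIM}. The inequality $|(s\partial_s)^k\e^{-s}|\le C_k(1-\e^{-s})$ for $k\ge1$ shows that $w$ is smooth, with
\begin{equation}\label{derw}
|w^{(k)}|\le C_kw .
\end{equation}
In particular $w(y+h)/w(y)$ is bounded for $|h|\le1$.

\section{Two expansions and their asymptotic behavior}

To a time $t$ and a position $x$ we attach the variables
\[
\varepsilon=\frac1{\sigma\sqrt t},\qquad\lambda=\log\varepsilon,\qquad y=x-3\lambda,
\]
so that $\e^x=\varepsilon^3\e^y$. Replacing $t$ by $t+1$ at fixed $x$ changes $(\varepsilon,\lambda,y)$ into $(\varepsilon\e^{-h},\lambda-h,y+3h)$, where $h=\frac12\log(1+\sigma^2\varepsilon^2)$. By Taylor's formula, this substitution defines a linear operator $\Theta$ on formal series $\sum_j\varepsilon^j\phi_j(\lambda,y)$ whose coefficients are polynomial in $\lambda$ and smooth in $y$. The operator $\Theta-1$ raises the degree in $\varepsilon$ by at least $2$.

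\subsection{The expansion near the front}

For $k\ge1$ let
\[
Q_k(\phi_1,\dots,\phi_k)(y)=\frac{(-1)^{k-1}}{k!}\,\E\sum_{i_1,\dots,i_k}\ \prod_{l=1}^k\phi_l(y+V_{i_l})\prod_{i\notin\{i_1,\dots,i_k\}}\big(1-w(y+V_i)\big),
\]
where the sum is over distinct indices. The positive operator $Q=Q_1$ is the linearization of $T$ at $w$.

To estimate these operators, \emph{mark} each point $V_i$ with probability $w(y+V_i)$, independently given the points. Let $\mathsf N$ be the number of marks. Then $\PP(\mathsf N\ge1)=Tw(y)=w(y)$ and $|Q_k(w,\dots,w)(y)|=\PP(\mathsf N=k)$. If $|\phi|\le\alpha w$ with $\alpha\le1$, expanding the product in $T(w+\phi)$ therefore gives
\begin{equation}\label{taylor}
\Big|T(w+\phi)-w-\sum_{k=1}^NQ_k(\phi,\dots,\phi)\Big|\le\alpha^{N+1}w .
\end{equation}

Call a function \emph{tempered} if it is bounded by $C(1+|y|)^dw(y)$ for some $C$ and $d$. Let $\cA$ be the space of smooth functions which are tempered together with all their derivatives. Call a smooth function \emph{small} if, for some $\eta>0$, it is $O(\e^{-(1+\eta)y})$ as $y\to+\infty$, and so is each of its derivatives. Let $\cC$ be the space of those $\phi\in\cA$ for which there is a polynomial, denoted by $[\phi]$, such that $\phi(y)-[\phi](y)\e^{-y}$ is small. This space is stable under differentiation.

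\begin{theo}\label{thlin}
\begin{enumerate}
\item We have $w\in\cC$ and $[w](y)=y+{\rm const}$. Moreover $(1-Q)w'=0$ and $(1-Q)w''=2Q_2(w',w')$.
\item The operator $Q_k$ maps $\cC^k$ into $\cC$. We have $[Q\phi]=P[\phi]$, and $[Q_k(\phi_1,\dots,\phi_k)]=0$ for $k\ge2$.
\item The map $1-Q:\cC\to\cC$ is onto, and its kernel is $\R w'$.
\end{enumerate}
\end{theo}

We look for a formal series $\Phi=\sum_{j\ge0}\varepsilon^j\phi_j$, with $\phi_0=w$ and $\phi_j\in\cC[\lambda]$, such that
\begin{equation}\label{inner}
\Theta\Phi=w+\sum_{k\ge1}Q_k(\Phi-w,\dots,\Phi-w).
\end{equation}
At order $j\ge1$ this equation reads $(1-Q)\phi_j=R_j$, where $R_j\in\cC[\lambda]$ is determined by $\phi_0,\dots,\phi_{j-1}$. In particular,
\begin{equation}\label{R12}
R_1=0,\qquad R_2=Q_2(\phi_1,\phi_1)-\tfrac32\sigma^2w'.
\end{equation}

\subsection{The expansion ahead of the front}

Let $r(\rho)$ be the analytic function defined near $0$ by
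\begin{equation}\label{defr}
\psi(r(\rho))=\frac{\sigma^2\rho^2}2,\qquad r(\rho)=\rho+r_2\rho^2+r_3\rho^3+\cdots,\qquad r_2=-\frac{\psi'''(0)}{6\sigma^2}.
\end{equation}
Fix $\rho_0>0$ such that $r$ is injective and $|r|\le\delta/2$ on a neighborhood of the disc $|\rho|\le2\rho_0$. For a finite sum $B(\rho)=\sum_{k\ge1}\rho^kB_k(\log\rho)$, with real polynomials $B_k$ and the principal logarithm, put
\[
F_B(t,x)=\frac1{\ii\sqrt{2\pi}}\int_{-\ii\rho_0}^{\ii\rho_0}\e^{\sigma^2t\rho^2/2-r(\rho)x}B(\rho)\,\dd\rho .
\]
This real function solves the linear equation exactly:
\begin{equation}\label{exact}
P_sF_B(t,\cdot)=F_B(t+s,\cdot).
\end{equation}

To expand it, we use the following function of $s>-1$:
\begin{equation}\label{defg}
g(s)=\frac1{\ii\sqrt{2\pi}}\int_{\ii\R}\e^{z^2/2}z^s\,\dd z=\frac{\sqrt\pi\,2^{s/2}}{\Gamma\big(\frac{1-s}2\big)} .
\end{equation}
It does not vanish at even integers, and it has simple zeros at odd integers. Define a linear form by $\langle z^k\log^lz\rangle=g^{(l)}(k)$. When $B_1=1$, define polynomials $p_j(\lambda,y)$ by the formal identity
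\begin{equation}\label{defp}
\sum_{j\ge0}\varepsilon^{j+2}p_j(\lambda,y)=\big\langle\e^{-r(\varepsilon z)(y+3\lambda)}B(\varepsilon z)\big\rangle,\qquad\log(\varepsilon z)=\lambda+\log z .
\end{equation}
There is no term of order $\varepsilon$, because $g(1)=0$. The polynomial $p_j$ involves only $B_1,\dots,B_{j+2}$, so (\ref{defp}) also makes sense for an infinite formal series $B$.

Finally, the Dirichlet modes of the heat equation are
\[
H_j(t,x)=\mathbf 1_{\{x>0\}}(-\partial_x)^{2j-1}\big(\varepsilon\e^{-\varepsilon^2x^2/2}\big),\qquad j\ge1 .
\]
The supremum of $|H_j(t,\cdot)|$ is a positive multiple of $t^{-j}$, and its Lipschitz constant is $O(t^{-j-1/2})$.

\subsection{Matching and stability}

\begin{defi}\label{defapp}
A family of functions $U_t$, defined for large $t$, is an approximate solution of order $K$ if:

(i) $|U_t|\le2$, $|\tilde U_t|\le C$, $\TV(\tilde U_t)\le Ct$, and $U_t=0$ on $(\sqrt t\log t,\infty)$;

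(ii) $\e^x|U_{t+1}-TU_t|(x)=O(t^{-K})$, uniformly in $x\in\R$;

(iii) $\tilde U_{t+s}=P_s\tilde U_t+O(t^{-K})$, uniformly on $[\ell_t,\infty)$ and in $s\in\TT\cap[0,1]$.
\end{defi}

The next two theorems construct approximate solutions and compare them with $u_t$.

\begin{theo}\label{thmatch}
Let $\bc=(c_2,c_3,\dots)$ be a real sequence.
\begin{enumerate}
\item There are a unique solution $\Phi$ of (\ref{inner}) and a unique formal series $B$ such that $B_1=1$, $B_{2j-1}(0)=c_j$ for $j\ge2$, and $[\phi_j]=p_j$ for $j\ge0$. The functions $\phi_0,\dots,\phi_{2j-3}$ do not depend on $c_j,c_{j+1},\dots$
\item For $N\ge2$, truncate $B$ after the term $B_{N+2}$ and set
\[
U_t^{N,\bc}(x)=\begin{cases}\sum_{j=0}^N\varepsilon^j\phi_j(\lambda,y)&\hbox{if }|x|\le2\ell_t,\\
\e^{-x}F_B(t,x)&\hbox{if }2\ell_t<x\le\sqrt t\log t,\\ 0&\hbox{otherwise.}\end{cases}
\]
Then $U^{N,\bc}$ is an approximate solution of order $N/2$.
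\item Uniformly on $\R$, $\tilde U_t^{N,\bc}=H_1(t,\cdot)+o(1/t)$. If $j\ge2$, $N,N'\ge2j$, and $c_i'=c_i$ for $i<j$, then uniformly on $\R$
\[
\tilde U_t^{N',\bc'}-\tilde U_t^{N,\bc}=(c_j'-c_j)H_j(t,\cdot)+o(t^{-j}).
\]
\end{enumerate}
\end{theo}

\begin{theo}\label{thstab}
Let $j\ge1$ be an integer, let $U$ be an approximate solution of order $j+2$, and put $\Delta_t=\tilde u_t-\tilde U_t$. If $j\ge2$, suppose that $\|\Delta_t\|_\infty=o(t^{1-j})$. Then there is $\alpha\in\R$ such that
\[
\|\Delta_t-\alpha H_j(t,\cdot)\|_\infty=o(t^{-j}).
\]
\end{theo}

\section{Proofs}

\subsection{Proof of Theorem \ref{thmain}}

\subsubsection{Proof of Theorem \ref{thmain} 1)}

Theorem \ref{thstab} with $U=0$ gives $\tilde u_t=\alpha H_1+o(1/t)$ uniformly, and clearly $\alpha\ge0$. The function $u_0$ is bounded away from $0$ on some interval, and $u_n(x)\ge\E\,u_0(x+M_n)$, with $u_0(\infty)=0$. Since $w$ is continuous and strictly decreasing, Theorem \ref{thaid} shows that $\liminf u_n(-\frac32\log n)>0$. Thus $\liminf n^{3/2}\|\tilde u_n\|_\infty>0$. If $\alpha$ were zero, Theorem \ref{thstab} with $j=2$ would give $\|\tilde u_t\|_\infty=O(t^{-2})$. Hence $\alpha>0$. Replacing $u_0$ by $u_0(\cdot+\log\alpha)$, which only changes $c$, we may assume that $\alpha=1$.

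We now choose $c_2,c_3,\dots$ successively so that
\begin{equation}\label{allorders}
\|\tilde u_t-\tilde U_t^{N,\bc}\|_\infty=o(t^{-j})
\end{equation}
for all $N\ge2j$ and all sequences $\bc$ beginning with $c_2,\dots,c_j$. For $j=1$ this follows from Theorem \ref{thmatch}.3. Suppose that it holds for $j-1$. Apply Theorem \ref{thstab} to $U^{2j+4,\bc}$ with $\bc=(c_2,\dots,c_{j-1},0,0,\dots)$, and take for $c_j$ the resulting coefficient of $H_j$. By Theorem \ref{thmatch}.3, (\ref{allorders}) holds for $j$.

Let $y$ be bounded from below, so that $\e^{-x}=O(t^{3/2})$. If $x\le2\ell_t$, then (\ref{allorders}) gives
\[
u_t(x)=\sum_{i=0}^{2j}\varepsilon^i\phi_i(\lambda,y)+o(t^{3/2-j}).
\]
If $x>2\ell_t$ this is also true, since $u_t(x)$ and the sum are both negligible. Now $j$ is arbitrary, and each $\phi_i$ is $O^*(1)$ on our range. Since $y=x+\frac32\log t+3\log\sigma$, we obtain (\ref{full}). By Theorem \ref{thmatch}.1, the functions $\phi_1,\dots,\phi_N$ involve only $c_2,\dots,c_{\lfloor N/2\rfloor+1}$. \qed

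\subsubsection{Proof of Theorem \ref{thmain} 2)}

Fix $\phi_*\in\cC$ with $(1-Q)\phi_*=-\frac32\sigma^2w'$. By (\ref{R12}) and Theorem \ref{thlin}, there are polynomials $A_1,A_2$ such that
\begin{equation}\label{phi12}
\phi_1=A_1(\lambda)w',\qquad\phi_2=\tfrac12A_1(\lambda)^2w''+A_2(\lambda)w'+\phi_* .
\end{equation}
We compute them from the relations $[\phi_j]=p_j$. Note that $[w']=1-[w]=1-p_0$. Formula (\ref{defg}) gives
\[
g(2)=-1,\quad g'(2)=-e_2,\quad g(3)=0,\quad g'(3)=\sqrt{2\pi},\quad g''(3)=2\sqrt{2\pi}\,e_3,\quad g(4)=3,
\]
where $e_2=\frac12(2-\gamma_E-\log2)$, $e_3=\frac12(1-\gamma_E+\log2)$ and $\gamma_E$ is Euler's constant. So $e_3-e_2=\log2-\frac12$.

Since $B_1=1$, there are polynomials $D_k$ such that, as formal series,
\begin{equation}\label{Bexp}
B(\rho)=\rho\exp\big\{r(\rho)\big(3\log\rho+D_1(\log\rho)\big)+\rho^2D_2(\log\rho)+\rho^3D_3(\log\rho)+\cdots\big\}.
\end{equation}
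Evaluate the $D_k$ at $\lambda+\log z$, and put $\omega=3\log z-y+D_1$. Then (\ref{defp}) gives
\[
p_0=\langle z^2\omega\rangle,\qquad p_1=\big\langle z^3(\tfrac12\omega^2+r_2\omega+D_2)\big\rangle,\qquad
p_2=\big\langle z^4(\tfrac16\omega^3+r_2\omega^2+r_3\omega+\omega D_2+D_3)\big\rangle .
\]

$\bullet$ The polynomial $p_0=[w]$ does not depend on $\lambda$, and $g(2)\ne0$. So $D_1$ is constant, and $\omega=3\log z-3e_2-p_0$.

$\bullet$ The relation $[\phi_1]=p_1$ now reads
\[
A_1(\lambda)(1-p_0)=\sqrt{2\pi}\,\big(-3p_0+9(e_3-e_2)+3r_2\big)+\langle z^3D_2(\lambda+\log z)\rangle .
\]
The coefficients of $y$ give $A_1=3\sqrt{2\pi}$. The last bracket is therefore independent of $\lambda$, so $D_2$ is affine. Its slope is
\begin{equation}\label{slope}
D_2'=3-9(e_3-e_2)-3r_2=\vartheta .
\end{equation}

$\bullet$ Modulo polynomials in $y$ alone and polynomials in $\lambda$ alone, we have $p_2\equiv\vartheta\lambda\langle z^4\omega\rangle\equiv-3\vartheta\lambda y$ and $[\phi_2]\equiv-A_2(\lambda)y$. Hence $A_2(\lambda)=3\vartheta\lambda+{\rm const}$.

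By part 1, (\ref{phi12}) and Taylor's formula,
\[
u_t(x)=w\big(y+3\sqrt{2\pi}\,\varepsilon+3\vartheta\lambda\varepsilon^2\big)+O(1/t).
\]
The argument of $w$ equals $x+m_t+3\log\sigma+O(1/t)$. This proves (\ref{univ}). \qed

\subsection{Proof of Theorem \ref{thfrag}}

The particles (\ref{defV}) form a branching L\'evy process, with $\psi(r)=(1+r)\kappa(\bar p)-\kappa(\bar p+\gamma r)$. Since $\gamma>1$ and the masses sum to $1$, the variable $\sum_i\e^{-\theta V_i}$ is bounded for $\theta$ close to $1$. Moreover,
\[
\Big|\E\sum_i\e^{-(1+\ii k)V_i}\Big|=\exp\Big\{-\int(1-\cos\gamma kx)\,\e^{-\bar px}L(\dd x)\Big\}.
\]
For every $R>0$, the integral is at least $\e^{-\bar pR}\big(\int(1-\cos\gamma kx)L(\dd x)-2L((R,\infty))\big)$. Taking $R$ large, we see that Assumption A implies Assumption B. For $u_0(x)=\mathbf 1_{(a,b)}(\e^{-x/\gamma})$ we have
\begin{equation}\label{dictionary}
\PP(\widetilde G_{v,a,b}(t)\ne\emptyset)=u_t\big(\gamma(v_{\min}-v)t\big),
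\end{equation}
and Theorem \ref{thmain} applies. \qed

\subsection{Proof of Theorem \ref{thlin}}

We use two lemmas, which are proved at the end of this subsection.

\begin{lem}\label{lemQ}
If $\phi_1,\dots,\phi_k$ are tempered, so is $Q_k(\phi_1,\dots,\phi_k)$. For $k\ge2$ this function is $O(\e^{-(1+\delta/4)y})$ on $\R_+$, and the same is true of $(\cL-Q)\phi_1$. The constants depend only on $k$ and on the bounds for the $\phi_l$. If the $\phi_l$ are continuous, so is $Q_k(\phi_1,\dots,\phi_k)$. If they have continuous tempered derivatives, then
\begin{equation}\label{derQ}
Q_k(\phi_1,\dots,\phi_k)'=\sum_lQ_k(\phi_1,\dots,\phi_l',\dots,\phi_k)+(k+1)Q_{k+1}(w',\phi_1,\dots,\phi_k).
\end{equation}
Consequently, for arguments in $\cA$, all the $Q_k$ take values in $\cA$, and the values of $\cL-Q$ and of $Q_k$, $k\ge2$, are small.
\end{lem}

\begin{lem}\label{lemtail}
If $\phi\in\cA$ and $(1-\cL)\phi$ is small, then $\phi\in\cC$ and $[\phi]$ is affine.
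\end{lem}

\subsubsection{Proof of Theorem \ref{thlin} 1) and 2)}

Every translate of $w$ is a fixed point of $T$. Apply (\ref{taylor}) with $N=1$ to $\phi=w(\cdot+h)-w=hw'+O(h^2)w$, and let $h\to0$. This gives $w'=Qw'$, and then (\ref{derQ}) gives the equation for $w''$.

We have $0\le\cL w-w\le(\cL-Q)w$, and the derivative of $\cL w-w$ is $(\cL-Q)w'$. Hence $\cL w-w$ is small. By (\ref{derw}) and Lemma \ref{lemtail}, $w\in\cC$ and $[w]$ is affine. Its slope is $1$ by Theorem \ref{thaid}.

Let $\phi\in\cC$. For some $\eta\in(0,\delta]$, the function $\phi-[\phi]\e^{-y}$ and its derivatives are $O(\e^{-(1+\eta)y})$ on the whole line. Applying $\cL$, we see that $\cL\phi-\e^{-y}P[\phi]$ is small. Point 2 now follows from Lemma \ref{lemQ}. \qed

\subsubsection{Proof of Theorem \ref{thlin} 3)}

For $0<\eta<\delta/4$ and an integer $d\ge1$, put
\[
\mathsf a_d(y)=(1+y_-)^d\e^{-(1+\eta)y_+},\qquad\mathsf b_d(y)=(1+y_-)^d\e^{-y_+}.
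\]

$\bullet$ We first show that
\begin{equation}\label{green}
\sum_{n\ge0}Q^n\mathsf a_d\le C\,\mathsf b_d .
\end{equation}
Let $\pi(y)=\PP(\mathsf N\ge2)$, so that $Qw=w-\pi$. The function $\pi$ is non-increasing. It is positive, because the mean number of children is $\mathbf E\e^{S_1}>1$. We combine three functions.

Let $h_1(y)=-\e^{-(1+\eta)y_+}$. Then $(1-Q)h_1\ge-1$ everywhere. By Lemma \ref{lemQ} and monotone convergence, $(1-Q)h_1\sim(\e^{\psi(\eta)}-1)\e^{-(1+\eta)y}$ at $+\infty$, and $\psi(\eta)>0$.

Let $h_2(y)=y_-^dw(y)$. For $y\ge0$ we have $Qh_2\le\cL h_2\le C\e^{-(1+\delta)y}$. For $y\le0$,
\[
Qh_2(y)\le y_-^d\,Qw(y)+\E\sum_i\big((y+V_i)_-^d-y_-^d\big)_+\le h_2(y)-\pi(0)y_-^d+C(1+y_-)^{d-1}.
\]
It follows that $(1-Q)(h_1+h_2)\ge C^{-1}\mathsf a_d$ outside some compact interval $I$, and that this function is bounded from below on $I$.

Let $h_3=\min(w,A\e^{-y})$, with $A$ so large that $h_3=w$ on $I$. Since $Qw\le w$ and $Q\e^{-y}\le\e^{-y}$, we have $(1-Q)h_3\ge0$ everywhere. On $I$ we have $(1-Q)h_3\ge\pi$.

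For $A'$ large, $h=h_1+h_2+A'h_3$ therefore satisfies $0\le h\le C\mathsf b_d$ and $(1-Q)h\ge C^{-1}\mathsf a_d$. Applying $Q^n$ and summing over $n$ gives (\ref{green}).

$\bullet$ Since $\e^yw(y)\to\infty$, for each $\alpha>0$ we have $\mathsf b_d\le\alpha w+C_\alpha\mathsf a_d$. As $Q^nw\le w$ and $Q^n\mathsf a_d\to0$, we get $Q^n\mathsf b_d\to0$ pointwise. Thus, if $\chi=O(\mathsf a_d)$, the function
\[
\mathcal R\chi=\sum_{n\ge0}Q^n\chi
\]
is the only solution of $(1-Q)\phi=\chi$ which is $O(\mathsf b_d)$.

$\bullet$ We next show that $\phi=\mathcal R\chi$ is as smooth as $\chi$. Write $\tau_h\phi=\phi(\cdot+h)$. Differentiating only the factors $1-w$ in the definition of $Q$, we get
\[
\tau_hQ\phi-Q\tau_h\phi=2\int_0^h\tau_sQ_2(w',\tau_{h-s}\phi)\,\dd s .
\]
By Lemma \ref{lemQ}, the integrand is $O(\mathsf a_{d'})$ for some $d'\ge d$, uniformly in $|h|\le1$. By uniqueness,
\[
\tau_h\phi-\phi=\mathcal R\Big(\tau_h\chi-\chi+2\int_0^h\tau_sQ_2(w',\tau_{h-s}\phi)\,\dd s\Big).
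\]
By dominated convergence, $\phi$ is continuous if $\chi$ is. If moreover $\chi'$ is continuous and $O(\mathsf a_{d''})$ for some $d''$, we divide by $h$ and obtain
\[
\phi'=\mathcal R\big(\chi'+2Q_2(w',\phi)\big).
\]
An induction on $k$, using (\ref{derQ}), now gives the following. If $\chi$ and its first $k$ derivatives are continuous and $O(\mathsf a_d)$ for some $d$, then $\mathcal R\chi$ and its first $k$ derivatives are continuous and $O(\mathsf b_{d'})$ for some $d'$.

$\bullet$ We can now conclude. Since $S_1$ is centered and non-degenerate, $1-P$ maps the polynomials onto the polynomials, and its kernel consists of the affine ones. Every polynomial is of the form $[\phi]$ with $\phi\in\cC$. By point 2, it is thus enough to solve $(1-Q)\phi=\chi$ when $\chi\in\cA$ is small. Taking $\eta$ small enough, we have just seen that $\phi=\mathcal R\chi$ belongs to $\cA$. The function $(1-\cL)\phi=\chi-(\cL-Q)\phi$ is small, so $\phi\in\cC$ by Lemma \ref{lemtail}.

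Finally, let $\phi\in\cC$ satisfy $Q\phi=\phi$. Then $[\phi]$ is affine. After subtracting a multiple of $w'$, we may assume that $[\phi]$ is constant. Then $\phi=O(\mathsf b_d)$ for some $d$, and $\phi=0$ by uniqueness. \qed

\subsubsection{Proof of Lemma \ref{lemQ}}

Let $Y$ be the maximum of $1+|y+V_i|$ over the marked points, with $Y=0$ if there is none. For some $d$,
\begin{equation}\label{boundQ}
|Q_k(\phi_1,\dots,\phi_k)(y)|\le C\,\E[Y^d;\ \mathsf N=k].
\end{equation}
We have $w(z)\le C\e^{-\delta|z|/2}\e^{-(1-\delta)z}$ on $\R$. Therefore
\begin{equation}\label{expmarked}
\E\sum_{i\ {\rm marked}}\e^{\delta|y+V_i|/2}\le C\e^{-(1-\delta)y}.
\end{equation}
Hence $\PP(Y>1+z)\le C\e^{|y|-\delta z/2}$, and $\E Y^d\le C(1+|y|)^d$. This is the required bound for $y\le0$.

Let $y\ge0$ and $\Sigma=\sum_iw(y+V_i)$. Using $w(z)\le C\e^{-\theta z}$ with $\theta<1$ close to $1$, we get
\[
\E[\mathsf N;\ \mathsf N\ge2]\le\E\min(\Sigma,\Sigma^2)\le\E\Sigma^{1+\delta}\le C\e^{-(1+\delta/2)y}.
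\]
Both $|(\cL-Q)\phi_1|$ and $|Q_k(\phi_1,\dots,\phi_k)|$, $k\ge2$, are at most
\[
C\,\E\sum_{i\ {\rm marked}}(1+|y+V_i|)^d\,\mathbf 1_{\{\mathsf N\ge2\}}.
\]
Apply H\"older's inequality for the measure $\E\sum_{i\ {\rm marked}}$, with a large exponent on the first factor. By (\ref{expmarked}), the result is $O(\e^{-(1+\delta/4)y})$. Since $|\cL\phi_1|\le\e^{-y}P|\tilde\phi_1|$, the function $Q\phi_1$ is tempered too.

The factors $1-w(y+V_i)$ increase with $y$, and $w(y+h)/w(y)$ is bounded for $|h|\le1$. So for $y\in[y_1-1,y_1]$, the integrands defining $Q_k$ and the terms of (\ref{derQ}) are dominated by a multiple of their majorants at $y_1$. Dominated convergence gives the continuity and (\ref{derQ}). The last assertion follows by iterating (\ref{derQ}), since $\cL$ commutes with differentiation. \qed

\subsubsection{Proof of Lemma \ref{lemtail}}

Let $f=\tilde\phi$ and $\chi=(1-P)f$. For every $\eta\in(0,\delta]$, $f$ and its derivatives are $O(\e^{\eta y})$ on $\R$. So for $\eta$ small, $\chi$ and its derivatives are $O(\e^{-2\eta|y|})$. The transform $\hat\chi(r)=\int\e^{ry}\chi(y)\dd y$ is then analytic and rapidly decreasing in the strip $|\Re r|\le\eta$.

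Decrease $\eta$ if necessary. By Cram\'er's condition, the only zero of $1-\mathbf E\e^{-rS_1}$ in this strip is a double zero at $0$, and this function is bounded away from zero at infinity. On the line $\Re r=-\eta$ we have $\hat\chi(r)=(1-\mathbf E\e^{-rS_1})\hat f(r)$. Hence
\[
f(y)=\frac1{2\pi\ii}\int_{\Re r=-\eta}\frac{\e^{-ry}\hat\chi(r)}{1-\mathbf E\e^{-rS_1}}\,\dd r .
\]
Move the line to $\Re r=\eta$. The residue at $0$ is affine in $y$, and the new integral is $O(\e^{-\eta y})$ together with its derivatives. \qed

\subsection{Proof of Theorem \ref{thmatch}}

We need the following properties of $F_B$, proved at the end of this subsection.

\begin{lem}\label{lemF}
Let $B$ be a finite sum.
\begin{enumerate}
\item If $B_i=0$ for $i<k$, then $F_B$ and $\partial_xF_B$ are $O^*(\varepsilon^{k+1})$ for $|x|\le t^{3/4}$.
\item $F_B$ is negligible for $\sqrt t\log t\le x\le t^{3/4}$.
\item If $B(\rho)=\rho^{2j-1}$, then $F_B=H_j+o(t^{-j})$ for $0\le x\le t^{3/4}$.
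\item If $B_1=1$, then $F_B(t,x)=\sum_{j=0}^N\varepsilon^{j+3}p_j(\lambda,y)+O^*(\varepsilon^{N+4})$ for $|x|\le3\ell_t$.
\item For $|x|\le t^{2/3}$ and $s\le1$, the event $\{|S_s|>\ell_t/2\}$ has a negligible contribution to $P_sF_B(t,x)$.
\end{enumerate}
All these estimates are uniform on the stated ranges.
\end{lem}

\subsubsection{Proof of Theorem \ref{thmatch} 1)}

Let $B_1=1$. Insert point 4 of Lemma \ref{lemF} in (\ref{exact}), at fixed $y$, and use point 5. An expansion in the scale $\varepsilon^j\lambda^l$ is unique, so the series $\Psi=\sum_j\varepsilon^jp_j\e^{-y}$ satisfies $\Theta\Psi=\cL\Psi$.

On the other hand, suppose that (\ref{inner}) holds up to order $j$. By Theorem \ref{thlin}, the series $\sum_i\varepsilon^i[\phi_i]\e^{-y}$ satisfies the same linear equation up to order $j$. At order $j$, this equation expresses $(1-P)p_j$ in terms of $p_0,\dots,p_{j-2}$. So if $[\phi_i]=p_i$ for $i<j$, then $(1-P)([\phi_j]-p_j)=0$, that is
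\begin{equation}\label{mismatch}
[\phi_j]-p_j=\alpha_1(\lambda)\,y+\alpha_0(\lambda)
\end{equation}
for some polynomials $\alpha_0,\alpha_1$.

By (\ref{defp}), with $k=j+2$, the polynomial $B_k$ enters $p_j$ only through the additive term
\[
\langle z^kB_k(\lambda+\log z)\rangle=\sum_{l\ge0}\frac{g^{(l)}(k)}{l!}B_k^{(l)}(\lambda),
\]
which does not depend on $y$. For even $k$, this map from polynomials to polynomials is bijective. For odd $k$ it is onto, and its kernel consists of the constants.

We construct $\phi_j$ and $B_{j+2}$ by induction. For $j=0$, both $[w]$ and $p_0$ are affine in $y$ with slope $1$, and a unique $B_2$ makes them equal. For $j\ge1$, Theorem \ref{thlin}.3 gives a solution of $(1-Q)\phi_j=R_j$, unique up to the addition of $A(\lambda)w'$ with $A$ a polynomial. Since $[w']$ has slope $-1$, exactly one $A$ gives $\alpha_1=0$ in (\ref{mismatch}), whatever $B_{j+2}$ is. We then choose $B_{j+2}$ so that $\alpha_0=0$. This choice is unique, except for the constant term when $j$ is odd, and that term is prescribed by $\bc$.

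The construction shows that $\phi_0,\dots,\phi_{2j-3}$, as well as $B_1,\dots,B_{2j-2}$ and $B_{2j-1}-c_j$, do not depend on $c_j,c_{j+1},\dots$ \qed

\subsubsection{Proof of Theorem \ref{thmatch} 2)}

Write $U=U^{N,\bc}$, $\ell=\ell_t$ and $K=N/2$. Let $\phi=\sum_{j=1}^N\varepsilon^j\phi_j$. It is tempered, uniformly in large $t$. For $|x|\le3\ell$,
\begin{equation}\label{innersize}
\phi(y)=O^*(\varepsilon)\,w(y),\qquad\e^xw(y)=O^*(\varepsilon^3),
\end{equation}
and the derivatives obey the same bounds. Together with Lemma \ref{lemF}.1, this gives condition (i) of Definition \ref{defapp}. It also shows that $U_t\ge0$ on $(-\infty,2\ell]$.

For $\ell/2\le x\le3\ell$, the difference $\e^y\phi_j-p_j$ is negligible, because $[\phi_j]=p_j$. By points 2 and 4 of Lemma \ref{lemF}, we have $\tilde U_{t'}=F_B(t',\cdot)+O(t^{-K})$ on $[\ell/2,t^{3/4}]$, for $t\le t'\le t+1$. With (\ref{exact}) and point 5, this proves (iii) for $\ell\le x\le t^{2/3}$. For larger $x$, both terms in (iii) are negligible.

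It remains to prove (ii). There are three regions.

$\bullet$ For $x\ge\ell$, it follows from (iii) and (\ref{nonlin}).

$\bullet$ For $x\le-\ell$, we have $\e^x|U_{t+1}-TU_t|\le4\e^x+P(\tilde U_t)_-(x)$. This is negligible.

$\bullet$ Let $|x|\le\ell$. Let $\phi^\circ$ be equal to $\phi$ at the positions in $[-2\ell,2\ell]$, and to $0$ elsewhere. The functions $U_t$ and $w+\phi^\circ$ agree on this interval, and at any other position $x'$ they differ by at most $C(1+|x'|)\e^{-x'}$. By (\ref{contr}), $\e^x|TU_t-T(w+\phi^\circ)|$ is negligible. By (\ref{taylor}) and (\ref{innersize}),
\[
T(w+\phi^\circ)=w+\sum_{k=1}^NQ_k(\phi^\circ,\dots,\phi^\circ)+O^*(\varepsilon^{N+1})\,w .
\]
Replacing $\phi^\circ$ by $\phi$ in this sum matters only if some marked point has $|V_i|>\ell$. As in (\ref{boundQ}), the change is at most $C\,\E\sum_{|V_i|>\ell}|V_i|^dw(y+V_i)$ for some $d$. After multiplication by $\e^x$ this is at most $C\,\mathbf E[|S_1|^{d+1};|S_1|>\ell]$, which is negligible.

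Finally, by Taylor's formula, $U_{t+1}(x)$ is the sum of the terms of $\Theta\Phi$ of order at most $N$, up to $O^*(\varepsilon^{N+1})w$. By (\ref{inner}), these terms cancel with those of $w+\sum_{k\le N}Q_k(\phi,\dots,\phi)$. What remains is $O^*(\varepsilon^{N+1})w$, and (\ref{innersize}) gives (ii). \qed

\subsubsection{Proof of Theorem \ref{thmatch} 3)}

Consider the second assertion. For $|x|\le2\ell_t$, the two sums agree up to order $2j-3$, so $\tilde U_t^{N',\bc'}-\tilde U_t^{N,\bc}=O^*(\varepsilon^{2j+1})$. The function $H_j$ obeys the same bound there. For $2\ell_t<x\le\sqrt t\log t$, the two series $B$ differ by $(c_j'-c_j)\rho^{2j-1}$ and by terms of degree at least $2j$, and we apply points 1 and 3 of Lemma \ref{lemF}. Elsewhere $H_j$ is negligible. The first assertion is proved in the same way, using $B_1=1$. \qed

\subsubsection{Proof of Lemma \ref{lemF}}

For $\rho=\alpha+\ii\zeta$ with $|\rho|\le2\rho_0$, (\ref{defr}) gives
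\begin{equation}\label{modulus}
\big|\e^{\sigma^2t\rho^2/2-r(\rho)x}\big|\le\exp\Big\{\frac{\sigma^2t}2(\alpha^2-\zeta^2)-\alpha x+C|x|(\alpha^2+\zeta^2)\Big\}.
\end{equation}
For $\alpha=0$, $|x|\le t^{3/4}$ and $t$ large, this is at most $\e^{-\sigma^2t\zeta^2/4}$. Point 1 follows.

For point 2, move the segment of integration to $\alpha=x/(\sigma^2t)$, joining it to $\pm\ii\rho_0$ by horizontal segments. The exponent in (\ref{modulus}) is at most $-x^2/(4\sigma^2t)$ on the vertical part, and at most $-t/C$ on the horizontal parts.

For point 3, replacing $r(\rho)$ by $\rho$ changes the integral by $O(x\varepsilon^{2j+2})=o(t^{-j})$. Extending it to $\ii\R$ has a negligible cost and yields $H_j$.

For point 4, only $|\rho|\le t^{-1/3}$ matters. There we expand $\e^{-r(\rho)x}$ in powers of $\rho$, the remainder of order $n$ being $O(|\rho|^n(1+|x|)^n)$. We integrate each term over $\ii\R$, with $\rho=\varepsilon z$, using (\ref{defg}) and its derivatives in $s$. This gives (\ref{defp}).

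Point 5 follows from point 1, the global bound $|F_B|\le C\e^{\delta|x|/2}$, and $\sup_{s\le1}\mathbf E\e^{\delta|S_s|}<\infty$. \qed

\subsection{Proof of Theorem \ref{thstab}}

Let $K=j+2$. Let $\G^0_s$ be the semigroup of Brownian motion with variance $\sigma^2$, killed on leaving $(0,\infty)$. It acts on a function by applying $\G_s$ to the odd extension of its restriction to $(0,\infty)$, and $\G^0_sf=0$ on $(-\infty,0]$. The proof rests on two lemmas. In both, we assume that
\begin{equation}\label{hyp}
\|\Delta_t\|_\infty=O(t^{-\beta})\quad\hbox{for some }\beta\in[0,K-2].
\end{equation}

\begin{lem}\label{lemheat}
Uniformly in $t'\in[2t,12t]$ such that $t'-t$ is an integer,
\[
\|\Delta_{t'}-\G^0_{t'-t}\Delta_t\|_\infty=O(t^{-\beta-1/14}).
\]
\end{lem}

\begin{lem}\label{lemgain}
Let $\beta'\in(\beta,\beta+1/14)$ be a non-integer. If $[\beta,\beta']$ contains no positive integer, then $\|\Delta_t\|_\infty=O(t^{-\beta'})$. If it contains the positive integer $i$, then $\|\Delta_t-\alpha H_i(t,\cdot)\|_\infty=O(t^{-\beta'})$ for some $\alpha\in\R$.
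\end{lem}

The bound (\ref{hyp}) holds for $\beta=0$. Apply Lemma \ref{lemgain} repeatedly, with a fixed irrational step smaller than $1/14$. When we cross an integer $i<j$, the coefficient $\alpha$ vanishes, because $\|\Delta_t\|_\infty=o(t^{1-j})$. So we can go on until we cross $j$, and this proves the theorem. \qed

\subsubsection{Proof of Lemma \ref{lemheat}}

Put $\ell=\ell_{12t}$, and let $s$ range over $[t/2,12t]$. By (\ref{contr}), Lemma \ref{apriori} and Definition \ref{defapp},
\begin{align}
&|\Delta_{s+1}|\le P|\Delta_s|+O(t^{-K})\quad\hbox{and}\quad|\Delta_s(x)|\le3\e^x&&\hbox{on }\R,\label{sub}\\
&\Delta_{s+1}=P\Delta_s+O(t^{-K})&&\hbox{on }[\ell,\infty).\label{free}
\end{align}

$\bullet$ We first bound $\Delta$ near the origin. For $s\in[t,12t]$, iterate (\ref{sub}) backwards for $\lfloor t/2\rfloor$ steps, stopping the walk when it enters $(-\infty,-\ell)$. By Theorem \ref{thrw}.1,
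\begin{equation}\label{bdry}
|\Delta_s(x)|\le Ct^{-\beta}\,\mathbf P\Big(x+\min_{k\le t/2}S_k\ge-\ell\Big)+3\e^{-\ell}+Ct^{1-K}\le Ct^{-\beta-1/2}(x_++\ell).
\end{equation}
The function $x+\ell$ is superharmonic for $\G^0$, so $\G^0_{s-t}\Delta_t$ satisfies the same bound. Both functions are therefore $O(t^{-\beta-1/14})$ for $x\le t^{3/7}$.

$\bullet$ Now let $x>t^{3/7}$, and let $n\in[t^{5/7},3t^{5/7}]$ be an integer. Started from $x$, the walk and the Brownian motion have a negligible probability of going below $\ell$ before time $n$. By (\ref{free}) and Theorem \ref{thrw}.2, and since $\TV(\Delta_s)=O(t)$,
\[
\Delta_{s+n}(x)=P^n\Delta_s(x)+O(t^{1-K})=\G^0_n\Delta_s(x)+O(t^{-\beta-5/14}).
\]

Cut $[t,t']$ into $O(t^{2/7})$ intervals $[s_k,s_{k+1}]$ of such lengths $n$. Let $E_k$ be the supremum of $|\Delta_{s_k}-\G^0_{s_k-t}\Delta_t|$ on $(0,\infty)$. Then $E_0=0$, and the two estimates give
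\[
E_{k+1}\le\max\big(Ct^{-\beta-1/14},\ E_k+Ct^{-\beta-5/14}\big).
\]
Since $2/7-5/14=-1/14$, all the $E_k$ are $O(t^{-\beta-1/14})$. On $(-\infty,0]$ we use (\ref{bdry}). \qed

\subsubsection{Proof of Lemma \ref{lemgain}}

Fix $s\in\TT\cap[0,1)$ and consider first times $t\in s+\mathbb Z_+$. All constants below are uniform in $s$.

Let $t_k=s+3^k$ for $k\ge k_0$, with $k_0$ large. Let $d_k$ be the odd extension of $\Delta_{t_k}\mathbf 1_{(0,\sqrt{t_k}\log t_k]}$. On $(0,\infty)$ it differs negligibly from $\Delta_{t_k}$. Put $f_{k_0}=d_{k_0}$ and $f_k=d_k-\G_{t_k-t_{k-1}}d_{k-1}$ for $k>k_0$. By Lemma \ref{lemheat}, $\|f_k\|_\infty=O(t_k^{-\beta-1/14})$. For $|x|>2\sqrt{t_k}\log t_k$ we also have $|f_k(x)|\le C\e^{-x^2/(8\sigma^2t_k)}$. Hence, for every $i\ge1$,
\begin{equation}\label{moments}
\int|f_k(x)|\,(|x|+\sqrt{t_k})^{2i-1}\dd x\le C_i\,t_k^{\,i-\beta'}.
\end{equation}
Given a large $t$, choose $n$ with $4t_n\le t\le12t_n$. By Lemma \ref{lemheat} and telescoping,
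\begin{equation}\label{telescope}
\Delta_t=\mathbf 1_{(0,\infty)}\sum_{k=k_0}^n\G_{t-t_k}f_k+O(t^{-\beta'}).
\end{equation}

The Fourier transform of $\G_{t-t_k}f_k$ is $\e^{-\sigma^2t\zeta^2/2}h_k(\zeta)$, where $h_k(\zeta)=\e^{\sigma^2t_k\zeta^2/2}\int\e^{\ii\zeta x}f_k(x)\dd x$. The function $h_k$ is odd, and (\ref{moments}) gives
\[
|h_k^{(2i-1)}(\zeta)|\le C_i\,t_k^{\,i-\beta'}\e^{\sigma^2t_k\zeta^2}.
\]
Let $J=\lceil\beta'\rceil$. Expand $h_k$ at $0$ with a remainder of order $2J-1$, and invert the Fourier transform. Since $t\ge4t_k$, we obtain on $(0,\infty)$
\[
\G_{t-t_k}f_k=\sum_{1\le i<J}\alpha_{i,k}H_i(t,\cdot)+O\big(t_k^{J-\beta'}t^{-J}\big),\qquad|\alpha_{i,k}|\le Ct_k^{\,i-\beta'},
\]
where $\alpha_{i,k}$ does not depend on $t$. As $J>\beta'$, the remainders for $k\le n$ add up to $O(t^{-\beta'})$. As $i<\beta'$, the series $\alpha_i=\sum_k\alpha_{i,k}$ converges, and its tail beyond $n$ is $O(t^{i-\beta'})$. So (\ref{telescope}) becomes
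\[
\Delta_t=\sum_{1\le i<\beta'}\alpha_iH_i(t,\cdot)+O(t^{-\beta'}).
\]
By (\ref{hyp}), $\alpha_i=0$ for $i<\beta$, and at most one term remains.

When $\TT=\R_+$, we must check that its coefficient $\alpha_i=\alpha_i(s)$ does not depend on $s$. By (\ref{defect}) and Definition \ref{defapp} (iii), $\Delta_{n+s}=P_s\Delta_n+O(n^{-K})$ on $[\ell_n,\infty)$. Also $P_sH_i(n,\cdot)=H_i(n+s,\cdot)+o(n^{-i})$. Letting $n\to\infty$ gives $\alpha_i(s)=\alpha_i(0)$. \qed

\section{Comparison with the subcritical rates}

\noindent{\it Proof of Proposition \ref{propK}.} The argument is valid under Assumption B, for any $u_0$ as in Theorem \ref{thmain}.

$\bullet$ We first identify the constant in (\ref{sharp}). Let $0<r\le\delta/2$ and $h_t(x)=\e^{rx-t\psi(r)}\tilde u_t(x)$. Let $P^{(r)}_s$ be the semigroup of $S$ under the Esscher transform with density $\e^{-rS_s-s\psi(r)}$. The increments then have mean $-\psi'(r)$ and variance $\psi''(r)$ per unit time. By (\ref{defect}), for $s\le1$,
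\begin{equation}\label{tilted}
0\le P^{(r)}_sh_t-h_{t+s}\le C\e^{-t\psi(r)-\delta|x|/2}.
\end{equation}
So $\int h_t$ decreases to a limit $\mathcal K(r)$, and, uniformly in $r$ and $t$,
\begin{equation}\label{Kt}
\mathcal K(r)=\int h_t+O\big(r^{-2}\e^{-t\psi(r)}\big).
\end{equation}

Fix $r$. We use the local limit theorem (\cite{Sto}, and \cite{BD} for L\'evy processes): for a directly Riemann integrable $h$, the function $\sqrt{2\pi t\psi''(r)}\,P_t^{(r)}h$ is uniformly bounded, and its value at $t\psi'(r)+O(1)$ tends to $\int h$. Summing (\ref{tilted}) between an integer $n$ and $t$ gives
\[
0\le P^{(r)}_{t-n}h_n-h_t\le C_r\sum_{n\le k<t}\frac{\e^{-k\psi(r)}}{\sqrt{1+t-k}}\le C_r\,\e^{-n\psi(r)/2}\,t^{-1/2}.
\]
The function $h_n$ has locally bounded variation and exponential tails, so it is directly Riemann integrable. Letting $t\to\infty$ and then $n\to\infty$, we get $\sqrt{2\pi t\psi''(r)}\,h_t(t\psi'(r))\to\mathcal K(r)$.

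For a fragmentation and $v=\kappa'(\bar p+\gamma r)$, we have $\psi'(r)=\gamma(v_{\min}-v)$ and $\psi(r)-(1+r)\psi'(r)=C(v)$. By (\ref{dictionary}), the equivalence (\ref{sharp}) thus holds with
\begin{equation}\label{KK}
K(v)=\mathcal K(r)\big/\sqrt{2\pi\psi''(r)} .
\end{equation}

$\bullet$ We now let $r\downarrow0$. A translation of $u_0$ multiplies $\mathcal K(r)$ by the exponential of an affine function of $r$. We may therefore assume that (\ref{allorders}) holds. Write $r=r(\rho)$ and fix a large $A$. Let $t$ be the integer part of $2A\sigma^{-2}\rho^{-2}\log(1/\rho)$, so that $\e^{-t\psi(r)}$ is of order $\rho^A$. Let $x_1=3\sigma^2t\rho$, which is smaller than $\sqrt t\log t$ for $\rho$ small.

Since $\tilde u_t\le P_t\tilde u_0$, the part $x\ge x_1$ of $\int\e^{rx}\tilde u_t$ is at most $C\e^{t\psi(2r)-rx_1}=O(1)$. The part $x\le2\ell_t$ is $O(\ell_t)$. On $[2\ell_t,x_1]$ we have $\e^{rx}\le\rho^{-7A}$, and we use (\ref{allorders}) with $j$ large compared with $A$. With the corresponding truncated series $B$, we get
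\[
\int\e^{rx}\tilde u_t\,\dd x=\int_0^{x_1}\e^{rx}F_B(t,x)\,\dd x+O(\ell_t)
=\frac1{\ii\sqrt{2\pi}}\int_{-\ii\rho_0}^{\ii\rho_0}\e^{\sigma^2tz^2/2}B(z)\,\frac{1-\e^{(r-r(z))x_1}}{r(z)-r}\,\dd z+O(\ell_t).
\]
Split the numerator into its two terms. Since $|B(z)|\le C|z|$ and $|r(z)-r|\ge|z-\rho|/C$, the first term contributes $O(1)$. In the second, move the segment to $\Re z=2\rho$, adding two horizontal segments. By (\ref{modulus}), the integral on the new contour is $O(1)$. The pole at $z=\rho$ contributes $\sqrt{2\pi}\,\e^{t\psi(r)}B(\rho)/r'(\rho)$. With (\ref{Kt}), this gives
\[
\mathcal K(r(\rho))=\sqrt{2\pi}\,\frac{B(\rho)}{r'(\rho)}+O(\rho^{A-2}).
\]
Since $A$ is arbitrary, this and (\ref{KK}) give the expansion to all orders. Its first terms are read from (\ref{Bexp}), where $D_1$ is constant and $D_2$ is affine with slope $\vartheta$, by (\ref{slope}). \qed

\end{document}
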